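# Horocycle orbits at prime and polynomial times on almost every hyperbolic surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on almost every closed hyperbolic surface of genus $g\ge2$, every horocycle orbit equidistributes at prime times, with a power saving. The same holds at polynomial times of degree less than $g$, hence at the squares when $g\ge3$. In every genus $g\ge 2$, on almost every surface, every orbit is dense at polynomial times of all degrees. For almost every cusped surface with enough moduli, every non-periodic orbit is dense at the primes and at the squares. All results are unconditional.

## 1. Introduction

Let $G=\mathrm{PSL}_2(\mathbb R)$, and let $h_t(z)=z+t$ and $a_T(z)=Tz$. For a lattice $\Gamma<G$, let $\mu$ be the Haar probability measure on $X=G/\Gamma$. Every non-periodic orbit of the horocycle flow $h_t$ equidistributes in $X$ [Fu, DS]. Conjectures of Margulis [Mar] and Shah [Sh] predict that this remains true, for every non-periodic point, when the orbit is sampled at primes or at polynomial times.

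### Previous results

* For almost every point, the statements for primes and integer polynomials follow from Bourgain's ergodic theorems [Bou]. Katz [Kat] bounded the dimension of the set of exceptional points for polynomial times.
* For every point of a compact quotient, Venkatesh [V] proved equidistribution at times $k^\alpha$ for $\alpha$ slightly above $1$. After [TV], Flaminio, Forni and Tanis [FFT] reached $\alpha<14/13$. Streck [Stre] treated non-compact quotients for $\alpha$ close to $1$.
* Sarnak and Ubis [SU] showed that non-periodic prime orbits on the modular surface are dense in a set of positive measure. McAdam [Mc] treated almost primes. Using [LMW], Forni, Kanigowski and Radziwiłł [FKR] proved equidistribution at products of two primes for cocompact arithmetic lattices and the modular group.
* For non-compact quotients, Kanigowski and Radziwiłł [KR] proved density at times $k^\alpha$ for $1<\alpha<2$. They also proved density at primes, assuming a Hardy–Littlewood conjecture. Andritsch [An] extended the first result to $\mathrm{SL}_2\times\mathrm{SL}_2$.

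To our knowledge, there was no lattice for which all non-periodic orbits were known even to be dense at the primes or at the squares.

### New results

Let $\mathcal T$ be the Teichmüller space of lattices of a given signature, and let $d=\dim_{\mathbb R}\mathcal T$. For genus $g$ with $c$ cusps and cone points in total, $d=6g-6+2c$. A set of Hausdorff dimension less than $d$ has zero Weil–Petersson measure.

**Theorem A.** *Let $\alpha\ge1$ and $d+2>6\alpha$. Let $0<t_1<t_2<\cdots$ satisfy $t_{k+1}-t_k\asymp k^{\alpha-1}$, and let $b_k\in\mathbb C$ satisfy $|b_k|\le1$. There is a set $\mathcal E\subset\mathcal T$ with*
$$\dim_H\mathcal E\le d+3-\frac{d+2}{2\alpha}<d$$
*and the following property. For every $\Gamma\notin\mathcal E$ and every compact $K\subset X$ there are $C,\delta>0$ such that*
$$\Big|\sum_{k\le M}b_k\Big(f(h_{t_k}x)-\int f\,d\mu\Big)\Big|\le C\|f\|_{\rm Lip}M^{1-\delta}$$
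*for all Lipschitz $f$ supported in $K$ and all $x,M$ with $a_{t_M}^{-1}x\in K$.*

When $X$ is compact we take $K=X$, so there is no restriction on $x$ or $M$.

**Theorem B.** *Suppose the lattices in $\mathcal T$ are cocompact and $d\ge6$. Let $t_k$ increase to infinity with $t_{k+1}/t_k\to1$. For all $\Gamma$ outside a set of Hausdorff dimension at most $d/2+2$, the set $\{h_{t_k}x\}$ is dense for every $x\in X$.*

Below, $P$ ranges over non-constant integer polynomials with positive leading coefficient. Because Theorem A saves a power of $M$, we may take $b_k$ to be the indicator function of the primes.

**Corollary 1.** *For almost every closed hyperbolic surface of genus $g\ge2$, the following hold for every $x\in X$.*

1. *There is $\delta>0$ such that, uniformly in $x$,*
$$\frac1{\pi(M)}\sum_{p\le M}f(h_px)=\int f\,d\mu+O\big(\|f\|_{\rm Lip}M^{-\delta}\big).$$
2. *If $\deg P<g$, the sequences $h_{P(k)}x$ and $h_{P(p)}x$ equidistribute, also with a power saving.*
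3. *For $P$ of any degree, both sequences are dense.*

For a fixed real $\alpha\ge1$, the times $k^\alpha$ give equidistribution on almost every surface when $\alpha<g-2/3$, and density for all $\alpha$. Part 1 also provides a mixing system satisfying a prime number theorem at every point, as asked for in [Kan, Problem 1.4].

**Corollary 2.** *Suppose the lattices in $\mathcal T$ have cusps and $d\ge6$. For almost every $\Gamma$, every non-periodic $x$, and every $P$ with $\deg P\le d/6$, the sets $\{h_{P(k)}x\}$ and $\{h_{P(p)}x\}$ are dense.*

Indeed, for non-periodic $x$ the geodesic $a_T^{-1}x$ does not diverge. Theorem A therefore gives equidistribution along a sequence $M\to\infty$.

We do not prove the conjectures for any specified lattice, such as the modular group. At the generality of Theorems A and B an exceptional set is unavoidable, since $b_k$ or $t_k$ can be adapted to a given orbit.

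### Method

Put
$$D=d+3,\qquad m=d/2+1\ge4.$$
A surface together with a starting point has $D$ parameters. An orbit of length $T$ is determined by these parameters, after renormalization, to precision $1/T$. We show that $N$ well-spread sampling times are biased for only a proportion of about $N^{-m}$ of the parameters. Each surface has about $T^3$ distinguishable starting points, so most surfaces have no biased orbit once $N^m$ exceeds $T^3$ by a power.

One group of sampling times gives a variance bound $N^{-1}$. It uses two parameter directions: one shifts that part of the orbit and one stretches it. The main task is to make $m$ groups independent. The stretching rates form a martingale, and we show that they are large and transverse at most scales.

The use of martingales for Zygmund functions follows Makarov [Mak]. The passage to transverse groups is in the spirit of Bourgain and Guth [BG]. Theorem B is an analogue of a theorem of Boshernitzan on dilations modulo one [Bos].

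## 2. Deforming the lattice

Fix $\Gamma\in\mathcal T$. Choose a real basis $\beta_1,\dots,\beta_d$ of its harmonic Beltrami differentials, of sufficiently small norm, and extend them to $\mathbb C$ by reflection. For $\tau\in\mathbb C^d$ with $|\tau|<2$, let $w^\tau$ be the quasiconformal map of the sphere with coefficient $\sum\tau_i\beta_i$ fixing $0,1,\infty$. We use these standard facts [AB, Ga].

* The maps $w^\tau$ are uniformly quasiconformal. The value $w^\tau(z)$ is jointly continuous, and holomorphic in $\tau$.
* For real $\tau$, the map $w^\tau$ preserves $\mathbb H$ and its boundary. The elements $\rho_\tau(\gamma)=w^\tau\gamma(w^\tau)^{-1}\in G$ depend analytically on $\tau$. The map $\tau\mapsto\Gamma_\tau=\rho_\tau(\Gamma)$ is an analytic chart of $\mathcal T$.
* For real $\tau$ and $\dot\tau$, if $\partial_{\dot\tau}w^\tau$ vanishes on $\mathbb R$, then $\dot\tau=0$.

Countably many sets $\{\Gamma_\tau:|\tau|\le1\}$ cover $\mathcal T$, so we work in one chart.

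Let $\mathcal R=\{\tau\in\mathbb R^d:|\tau|<2\}\times G$. From now on $p=(\tau,g)$ denotes a point of $\mathcal R$. Put
$$x_p=g\Gamma_\tau,\qquad \Phi_p=g\circ w^\tau,\qquad \Gamma_p=\Phi_p\Gamma\Phi_p^{-1}.$$
The group $\Gamma$ acts freely and properly on $\mathcal R$ by $(\tau,g)\mapsto(\tau,g\rho_\tau(\gamma))$.

Fix a compact set $\mathcal C\subset\mathcal R$. Estimates are uniform for $p\in\mathcal C$ unless stated otherwise. For $v=(\dot\tau,Q)\in\mathbb R^d\times\mathfrak{sl}_2(\mathbb R)=\mathbb R^D$, put
$$p\oplus v=(\tau+\dot\tau,e^Qg),\qquad \phi_v=\Phi_{p\oplus v}\circ\Phi_p^{-1},\qquad V_v(s)=\frac{d}{dt}\Big|_{t=0}\phi_{tv}(s).$$
The map $\phi_v$ is also defined for small complex $v$. The function $V_v$ depends linearly on $v$, and $Q\mapsto V_{(0,Q)}$ is an isomorphism onto the polynomials of degree at most two.

**Lemma 1.** *For small $v\in\mathbb C^D$ and distinct $s,s'\in[-5,5]$,*
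$$\phi_v(s)=s+O(|v|),\qquad \frac{\phi_v(s)-\phi_v(s')}{s-s'}=\exp O\Big(|v|\log\frac{20}{|s-s'|}\Big).\tag{1}$$
*For every $v$, on any interval $[a,b]\subset[-5,5]$, the function $V_v$ differs from its linear interpolant by $O\big((b-a)|\dot\tau|+(b-a)^2|v|\big)$.*

*Proof.* The maps $\phi_v$ are uniformly quasiconformal and close to the identity. Hence they are uniformly bounded, quasisymmetric and bi-Hölder on $[-5,5]$. Cauchy's estimate gives the first bound.

The quotient in (1) is holomorphic in $v$, non-vanishing, and equal to $1$ at $v=0$. The real part of its logarithm is $O(\log(20/|s-s'|))$. The Borel–Carathéodory inequality gives the second bound.

For $s\in[a,b]$, the quotient $(\phi_v(s)-\phi_v(a))/(\phi_v(b)-\phi_v(a))$ is bounded by quasisymmetry. Its derivative at $v=0$ is the interpolation error divided by $b-a$. Cauchy's estimate proves the last claim for $(\dot\tau,0)$. For $(0,Q)$ it is an elementary bound for quadratics. ∎

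Let $\mathbb P$ be normalized Lebesgue measure on $J=[-2,2)$. Let $I_l(s)$ be the dyadic interval of length $2^{-l}$ containing $s$, and let $\mathcal F_l$ be the corresponding filtration. Define the linear functional $S_l(s)$ by
$$S_l(s)v=\frac{V_v(b)-V_v(a)}{b-a},\qquad I_l(s)=[a,b).$$
Then $(S_l)$ is a martingale. Write $\|v\|_l=|\dot\tau|+2^{-l}|v|$. Lemma 1, applied to the triple of $I_l(s)$, gives
$$|(S_{l+1}-S_l)v|\ll\|v\|_l,\tag{2}$$
and, for $|s-s'|\le2^{-l}$,
$$V_v(s)-V_v(s')=(s-s')S_l(s)v+O(2^{-l}\|v\|_l).\tag{3}$$
In particular, for such $s,s'$,
$$|V_v(s)-V_v(s')|\ll(l+1)2^{-l}|v|.\tag{4}$$

**Heights.** For each parabolic fixed point of $\Gamma_p$, choose $\varsigma\in G$ conjugating its stabilizer to $\langle z\mapsto z+1\rangle$. The horoballs $\{\operatorname{Im}\varsigma z>1\}$ are disjoint, by Shimizu's lemma. Put $Y_p(z)=\operatorname{Im}\varsigma z$ on each of them, and $Y_p=1$ elsewhere. In the cocompact case $Y_p\equiv1$.

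The function $\log Y_p$ is $1$-Lipschitz in the hyperbolic metric. For each $Y_0$ there is a compact $\mathcal K\subset\mathbb H$ with $\{Y_p\le Y_0\}\subset\Gamma_p\mathcal K$ for all $p\in\mathcal C$. This follows from the statement for $\Gamma$, because the maps $\Phi_p^{\pm1}$ are uniformly continuous in the hyperbolic metric.

We use effective equidistribution of the continuous flow [Bu, FF, St]. For a fixed $\tau$ and compact $K\subset G/\Gamma_\tau$, there is $c\in(0,1/2]$ such that
$$\Big|\frac1L\int_0^Lf(h_{\pm u}g\Gamma_\tau)\,du-\int f\,d\mu\Big|\ll_{\tau,K}\|f\|_{\rm Lip}\Big(\frac{Y_{(\tau,g)}(iL)}L\Big)^c\tag{5}$$
for all $g\in G$, $L>0$ and Lipschitz $f$ supported in $K$. The cited results use Sobolev norms. Mollifying $f$ gives (5) with a smaller $c$.

## 3. The slopes are usually large

For a dyadic interval $I$, let $z_I=\operatorname{mid}(I)+i|I|$.

**Lemma 2.** *For each $Y_0$ there are $P_0\in\mathbb N$ and $\sigma>0$ with the following property. If $|\dot\tau|=1$, $|I|=2^{-l}$ and $Y_p(z_I)\le Y_0$, then*
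$$\mathbb E\big[((S_{l+P_0}-S_l)v)^2\mid I\big]\ge\sigma^2.$$

*Proof.* Use the cross-ratio
$$[s_1,s_2,s_3,s_4]=\frac{(s_1-s_2)(s_3-s_4)}{(s_2-s_3)(s_4-s_1)}.$$
For a quadruple $\zeta$ of distinct boundary points, put $c(\tau,\dot\tau;\zeta)=\partial_{\dot\tau}\log|[w^\tau\zeta]|$. This is continuous in all variables and $\Gamma$-invariant in $\zeta$. Since Möbius maps preserve cross-ratios,
$$c(\tau,\dot\tau;\Phi_p^{-1}\mathbf s)=\sum_{i=1}^4(-1)^{i+1}\frac{V_v(s_i)-V_v(s_{i+1})}{s_i-s_{i+1}},\qquad s_5=s_1.$$

If the lemma fails, there are $p_j,v_j,I_j$, with $|I_j|=2^{-l_j}$, for which the conditional expectation with $P_0=j$ tends to zero. Let $A_j\in G$ be the affine map taking $[0,1)$ to $I_j$.

Fix a quadruple $\mathbf s$ of distinct dyadic rationals in $[0,1]$. For large $j$, each difference quotient at $A_j\mathbf s$ is an average of $S_{l_j+j}v_j$ over a subinterval of $I_j$ of fixed relative length. It therefore equals $S_{l_j}v_j+o(1)$. Hence $c(\tau_j,\dot\tau_j;\Phi_{p_j}^{-1}A_j\mathbf s)\to0$.

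The height bound gives $\gamma_j\in\Gamma_{p_j}$ with $\gamma_jA_j$ bounded. Pass to a subsequence on which $p_j$, $\dot\tau_j$ and $\gamma_jA_j$ converge. By invariance and continuity, the limit $c(\tau,\dot\tau;\cdot)$ vanishes on all quadruples in some arc.

Some hyperbolic element of $\Gamma$ has its attracting fixed point inside that arc, so $c(\tau,\dot\tau;\cdot)$ vanishes identically. Taking $\zeta=(s,0,1,\infty)$ gives $\partial_{\dot\tau}w^\tau(s)=0$ for all real $s$. This contradicts $|\dot\tau|=1$. ∎

The next lemma is a standard Margulis function argument. It is trivial in the cocompact case.

**Lemma 3.** *Let $u_l(s)=Y_p(z_{I_l(s)})^{1/4}$. Then $\mathbb Eu_l\ll1$. For each $\eta>0$ there are $Y_0,c>0$ such that, for large $n$,*
$$\mathbb P\big(\#\{l\le n:u_l^4>Y_0\}>\eta n\big)\le2^{-cn}.$$

*Proof.* Inside one horoball, $Y_p(z)=\operatorname{Im}z/|az+b|^2$ for some real $a,b$. Also
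$$\frac1{|I|}\int_I|as+b|^{-1/2}ds\ll|az_I+b|^{-1/2}.$$
If $u_l$ is large in terms of $P$, then $z_I$ and the points attached to its $P$-th generation descendants lie in one horoball. In that case $\mathbb E[u_{l+P}\mid\mathcal F_l]\ll2^{-P/4}u_l$. So there are constants $P,B_0$ for which, in all cases,
$$\mathbb E[u_{l+P}\mid\mathcal F_l]\le u_l/4+B_0.$$
Since $u_0\ll1$ and $u_{l+1}\asymp u_l$, the first claim follows.

Let $B_1\ge4B_0$ and $\tilde u_l=u_l+B_1$. The conditional expectation of $\tilde u_{l+P}$ is always at most $(1+B_0/B_1)\tilde u_l$. It is at most $\frac34\tilde u_l$ when $u_l>B_1$. Consequently
$$\mathbb E\,(4/3)^{\#\{i<j:\,u_{iP}>B_1\}}\ll(1+B_0/B_1)^j.$$
Take $B_1$ large in terms of $\eta$ and apply Markov's inequality. The remaining indices are covered by $u_{l+1}\asymp u_l$. ∎

**Lemma 4.** *For $\eta,H>0$ there is $c>0$ such that the following holds for large $n$. Let $0\le n_0\le n$. For $n_0\le l\le n$, let $v_l=(\dot\tau_l,Q_l)$ be $\mathcal F_{n_0}$-measurable, with $|\dot\tau_l|=1$ and $|v_l|\le2^{n_0}$. Then*
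$$\mathbb P\big(\#\{l\in[n_0,n]:|S_lv_l|\le H\}>\eta n\big)\le2^{-cn}.$$

*Proof.* We start with an anti-concentration inequality; compare [GPZ]. If $|Z|\le1$, $\mathbb EZ=0$, $y\in\mathbb R$ and $j\ge1$, then
$$\mathbb E\,e^{-(y+Z)^2/(8j)}\le\exp\Big(-\frac{\mathbb EZ^2}{16j}-\frac{y^2}{8(j+1)}\Big).\tag{6}$$
Indeed, put $a=1/(8j)$. By Cauchy–Schwarz and Hoeffding's lemma, the left side is at most
$$e^{-ay^2}(\mathbb Ee^{-4ayZ})^{1/2}(\mathbb Ee^{-2aZ^2})^{1/2}\le e^{-(a-4a^2)y^2}e^{-a\mathbb EZ^2/2},$$
and $a-4a^2\ge1/(8(j+1))$.

Choose $Y_0$ from Lemma 3 with $\eta/8$ in place of $\eta$, and choose $P_0,\sigma$ from Lemma 2. Let $\chi_k$ be the indicator of $u_k^4\le Y_0$. Fix a large integer $P$ and let $l\ge n_0+PP_0$.

Consider the martingale $S_kv_l$ at the times $k=l-PP_0,\dots,l-P_0,l$. By (2), its increments are bounded by a constant $C_1\ge1$ independent of $P$. Divide by $C_1$ and apply (6) conditionally for $j=1,\dots,P$, starting with the last increment. With $\sigma_1=\sigma/C_1$, this gives
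$$\mathbb E\Big[\exp\Big(-\frac{(S_lv_l)^2}{8C_1^2}+\frac{\sigma_1^2}{16}\sum_{j=1}^P\frac{\chi_{l-jP_0}}j\Big)\Bigm|\mathcal F_{l-PP_0}\Big]\le1.$$
Let $A_l\in\mathcal F_l$ be the event that
$$|S_lv_l|\le H\qquad\text{and}\qquad\sum_{j\le P}\frac{\chi_{l-jP_0}}j\ge\frac12\sum_{j\le P}\frac1j.$$
Then $\mathbb P(A_l\mid\mathcal F_{l-PP_0})\le e^{H^2/8}P^{-\sigma_1^2/32}\le\eta/8$, once $P$ is large.

Apply Azuma's inequality in each residue class modulo $PP_0$. Outside a set of exponentially small probability, at most $\eta n/2$ of the events $A_l$ occur.

By double counting, the second condition in $A_l$ fails for at most $2\#\{k\le n:\chi_k=0\}$ indices $l$. By Lemma 3 this is at most $\eta n/4$, again outside an exponentially small set. The number of $l$ with $|S_lv_l|\le H$ is then at most $3\eta n/4+PP_0\le\eta n$. ∎

**Lemma 5.** *There is $c>0$ such that $\mathbb P(|V_v|\le t|v|)\ll t^c$ for all real $v\ne0$ and $0<t<1$.*

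*Proof.* We may assume $t$ is small. If $|\dot\tau|\le t^{1/4}|v|$, then $V_v$ is within $O(t^{1/4}|v|)$ of a quadratic of norm $\gg|v|$. The probability is then $O(t^{1/8})$.

Otherwise normalize $|\dot\tau|=1$. Put $n=\lfloor\frac34\log_2(1/t)\rfloor$ and $n_0=\lceil n/2\rceil$. Then $|v|\le2^{n_0}$, and our event is contained in $A=\{|V_v|\le2^{-n}\}$.

Let $H$ be a large constant. Suppose $n_0\le l\le n$ and $|S_lv|>H$ on a dyadic interval $I$ of length $2^{-l}$. By (3), $A\cap I$ has diameter less than $|I|/4$, so it meets at most two quarters of $I$.

Let $\mathcal N(s)$ count the even $l\in[n_0,n]$ with $|S_l(s)v|>H$. Conditioning successively on the even generations gives $\mathbb E[1_A2^{\mathcal N}]\le1$. By Lemma 4 with $\eta=1/10$, we have $\mathcal N\ge n/10$ outside an exponentially small set. Hence $\mathbb P(A)$ is exponentially small in $n$. ∎

## 4. The main estimate

Write $e(y)=e^{2\pi iy}$. Ellipsoids are solid and centred at the origin.

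**Proposition 6.** *Let $0<\varepsilon<1/100$ and $B\ge1$. There is $\delta\in(0,\varepsilon]$ such that the following holds for all large $N=2^n$ and all $p\in\mathcal C$.*

*Let $\Omega\subset\mathbb R^D$ be an ellipsoid that lies in the ball of radius $N^{-2\varepsilon}$ and contains the ball of radius $r$ in a linear hyperplane $\mathcal H$. Let $\Lambda r\ge N^{1+2\varepsilon}$. For $j$ in a finite set, let $s(j)\in J$ and*
$$\Psi_j(v)=\int_{1/2\le|\lambda|\le2}c_j(\lambda)\,e\big(\Lambda\lambda\phi_v(s(j))\big)\,d\lambda,\qquad\sum_j\|c_j\|_1\le N^B.$$
*Assume that*
$$\sum_{s(j)\in I}|\Psi_j(v)|\le N^{\delta-1}\tag{7}$$
*for all $v\in2\Omega$ and all dyadic $I$ of length $1/N$. Then*
$$\Big|\Big\{v\in\Omega:\Big|\sum_j\Psi_j(v)\Big|>N^{-\delta}\Big\}\Big|\le N^{-m+17m\varepsilon}|\Omega|.$$

*Proof.* Note that $\dim\mathcal H=2m$. Put $n_0=\lceil\varepsilon n\rceil$ and $\theta=\varepsilon/10$. For $U\subset J$ write $\Psi_U=\sum_{s(j)\in U}\Psi_j$. We choose constants in the order $\ell,H,\delta$.

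**Step 1: classes.** Put $s$ and $s'$ in the same class if:

* $I_{n_0}(s)=I_{n_0}(s')$, and
* for every multiple $l\le n$ of $\ell$, the coordinates of $S_l(s)$ and $S_l(s')$ have the same integer parts.

Each class is a union of dyadic intervals of length $1/N$. By (2), there are $O(2^{n_0}(C\ell)^{Dn/\ell})$ classes. Fix $\ell$ so large that this is at most $N^{2\varepsilon}$.

For $s,s'$ in one class and $n_0\le l\le n$,
$$|(S_l(s)-S_l(s'))v|\ll\ell|\dot\tau|+2^{-n_0}|v|.\tag{8}$$
For $(\dot\tau,0)$ this follows from (2). For $(0,Q)$ it holds because $V_{(0,Q)}$ is quadratic. Let $H$ be a sufficiently large constant multiple of $\ell$, as required in Step 4.

**Step 2: most tuples are transverse.** For $\mathbf y\in J^m$, let $\hat y_i$ be the left endpoint of $I_{n_0}(y_i)$. Put
$$\mathcal Y=\{v\in\mathcal H:V_v(\hat y_i)=0\text{ for all }i\},$$
so that $\dim\mathcal Y\ge m$. Call $\mathbf y$ *good* if both of the following hold.

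(a) For each $i$ there is a unit vector $e_i\in\mathcal H$ with $V_{e_i}(\hat y_k)=0$ for $k\ne i$, and $|V_{e_i}(\hat y_i)|\ge N^{-\theta}$.

(b) There is a set $\mathcal L$ of at most $\varepsilon n$ integers with the following property. For each $i$ and each $l\in[n_0,n]\setminus\mathcal L$, some $v_{i,l}=(\dot\tau,Q)\in\mathcal Y$ satisfies
$$|\dot\tau|=1,\quad|v_{i,l}|\le N^{3\theta},\quad S_l(y_k)v_{i,l}=0\ (k\ne i),\quad|S_l(y_i)v_{i,l}|>H.$$

We claim that $\mathbf y$ is good with probability at least $1-N^{-c}$, for some $c>0$.

For (a), fix the $y_k$ with $k\ne i$ and choose a unit vector $e_i\in\mathcal H$ satisfying the $m-1$ vanishing conditions. By Lemma 5, $|V_{e_i}(y_i)|\ge2N^{-\theta}$ except with polynomially small probability. By (4), replacing $y_i$ with $\hat y_i$ changes the value by $O(nN^{-10\theta})$.

For (b), the $\hat y_i$ are $N^{-\theta}$-separated except with probability $O(N^{-\theta})$. Suppose they are, and let $v\in\mathcal Y$. The quadratic $V_{(0,Q)}$ is $O(|\dot\tau|)$ at three separated points. Lagrange interpolation gives $|v|\ll N^{2\theta}|\dot\tau|$.

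Now fix the $y_k$ with $k\ne i$. Since $\dim\mathcal Y\ge m$, we can choose a nonzero $v_{i,l}\in\mathcal Y$ annihilated by the $m-1$ functionals $S_l(y_k)$. Normalize it so that $|\dot\tau|=1$. It depends on $y_i$ only through $\hat y_i$. When separation fails, use any unit vector $(\dot\tau,0)$ instead. Lemma 4 with $\eta=\varepsilon/m$ applies in the variable $y_i$. Taking the union of the exceptional scales over $i$ proves the claim.

Set $\delta=\min(\varepsilon,c/(3m))$.

**Step 3: reduction to boxes.** For each product of $m$ classes that contains a good tuple, fix one such tuple $\mathbf y$ and its set $\mathcal L$. Colour each $s$ by
$$\big(\lfloor2^{l+1}s\rfloor\bmod3\big)_{l\in\mathcal L}.$$
Two points of the same colour never have distance in $(2^{-l-1},2^{-l}]$ with $l\in\mathcal L$. A *box* is a product $U_1\times\dots\times U_m$, where $U_i$ consists of the points of one colour in the $i$-th class. There are at most $(N^{2\varepsilon}3^{\varepsilon n})^m\le N^{4m\varepsilon}$ boxes. They do not depend on $v$.

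Suppose $|\Psi_J(v)|>N^{-\delta}$. The classes $U$ with $|\Psi_U(v)|\ge\frac12N^{-\delta-2\varepsilon}$ contribute at least $\frac12N^{-\delta}$ in total. By (7), their union has probability at least $\frac18N^{-2\delta}$. Since $2m\delta<c$, the $m$-th Cartesian power of this union contains a good tuple. Pigeonholing the colours gives a box with
$$|\Psi_{U_i}(v)|\ge N^{-5\varepsilon}\qquad(1\le i\le m).$$
By Markov's inequality and the count of boxes, it now suffices to prove, for every box, that
$$\int_\Omega\prod_{i=1}^m|\Psi_{U_i}(v)|^2\,dv\ll N^{-m+2m\delta}|\Omega|.\tag{9}$$

**Step 4: proof of (9).** Insert a smooth cutoff $\chi\ge0$, equal to $1$ on $\Omega$ and supported in $2\Omega$. Obtain it from a fixed bump function by a linear change of variables. Its $k$-th derivatives along unit vectors of $\mathcal H$ are then $O_k(r^{-k})$.

Expand the product. Each term involves points $s_i,s_i'\in U_i$ for $1\le i\le m$. By (7), the terms with $\max_i|s_i-s_i'|\le1/N$ have total size $O(N^{-m+2m\delta})$ at every $v\in2\Omega$.

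For any other term, define $l$ by
$$2^{-l-1}<\max_i|s_i-s_i'|\le2^{-l}.$$
Then $n_0\le l\le n$, and the colouring ensures $l\notin\mathcal L$. The term is a superposition of functions $e(\Lambda\varphi(v))$, where
$$\varphi(v)=\sum_i(\lambda_i-\lambda_i')\phi_v(s_i)+\sum_i\lambda_i'\big(\phi_v(s_i)-\phi_v(s_i')\big).$$
Let $\omega_1,\omega_2$ be the differentials of these two sums at $v=0$. Put
$$\beta=\max_i|\lambda_i-\lambda_i'|,\qquad\Delta=\beta+2^{-l}.$$
We claim that $|(\omega_1+\omega_2)(\mathbf e)|\gg N^{-5\theta}\Delta$ for some unit vector $\mathbf e\in\mathcal H$.

*Case $\beta>2^{-l}N^{2\theta}$.* Choose $i$ with $|\lambda_i-\lambda_i'|=\beta$. By (a) and (4),
$$|\omega_1(e_i)|\ge\beta\big(N^{-\theta}-O(nN^{-10\theta})\big),\qquad|\omega_2(e_i)|\ll n2^{-l}\le n\beta N^{-2\theta}.$$
So we can take $\mathbf e=e_i$.

*Case $\beta\le2^{-l}N^{2\theta}$.* Choose $i$ maximizing $|s_i-s_i'|$. By (3), (8) and (b),
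$$\omega_2(v_{i,l})=\lambda_i'(s_i-s_i')S_l(y_i)v_{i,l}+O(\ell2^{-l}).$$
Its absolute value is at least $(H/4-O(\ell))2^{-l}\ge2^{-l}$, by the choice of $H$. Since $v_{i,l}\in\mathcal Y$, (4) gives
$$|\omega_1(v_{i,l})|\ll\beta nN^{-10\theta}N^{3\theta}=o(2^{-l}).$$
So we can take $\mathbf e=v_{i,l}/|v_{i,l}|$. This proves the claim.

By (1), $\varphi=O(\Delta)$ on the complex ball of radius $1/n$. Cauchy's estimates show that its derivatives of order $k$ are $O_k(n^k\Delta)$ on $2\Omega$. As $2\Omega$ has radius at most $2N^{-2\varepsilon}$, we get $|\partial_{\mathbf e}\varphi|\ge N^{-\varepsilon}\Delta$ throughout $2\Omega$. Since $r\le N^{-2\varepsilon}$, we also get $|\partial_{\mathbf e}^k\varphi|\ll_kr^{1-k}|\partial_{\mathbf e}\varphi|$ there.

Integrating by parts $A$ times in the direction $\mathbf e$, and using $\Delta\ge1/N$, gives
$$\int\chi(v)e(\Lambda\varphi(v))\,dv\ll_A(\Lambda rN^{-\varepsilon}\Delta)^{-A}|\Omega|\le N^{-\varepsilon A}|\Omega|.$$
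The coefficients of all the terms have total mass at most $N^{2mB}$. Taking $A$ large proves (9). ∎

## 5. Biased orbits are rare

Identify $G$ with the positively oriented triples of boundary points by $g\mapsto g\mathbf b$, where $\mathbf b=(0,1,\infty)$. Since $w^\tau$ fixes $\mathbf b$, the coset $x_p$ becomes the set of triples
$$\Pi_p=\Phi_p\Gamma\mathbf b,\qquad\text{and}\qquad\Pi_{p\oplus v}=\phi_v\Pi_p.$$

Let $\mathcal O\subset\mathbb R^3$ be the open set of positively oriented triples of finite points. For $\psi\in C_c(\mathcal O)$, define $f_\psi(x_p)=\sum_{q\in\Pi_p}\psi(q)$. Then
$$F_p(t):=f_\psi(h_ta_Tx_p)=\sum_{q\in\Pi_p}\psi(Tq+t),$$
where $t$ is added to each coordinate. By properness of the action on $\mathcal R$, a fixed compact subset of $\mathcal O$ contains $O(1)$ of the triples $Tq+t$, uniformly in $T$ and $t$.

Every coset meets $\mathcal O$. So, given $\tau$ and a compact $K\subset G/\Gamma_\tau$, a partition of unity writes each Lipschitz $f$ supported in $K$ as $f_\psi$. Here $\psi$ is supported in a compact set independent of $f$, and $\|\psi\|_{\rm Lip}\ll\|f\|_{\rm Lip}$.

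Fix a compact $\mathcal S\subset\mathcal O$. Fix a real even Schwartz function $W$ whose Fourier transform equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put $W_L(u)=L^{-1}W(u/L)$.

Let $\nu$ be a finitely supported complex measure on $[0,1]$ of total variation at most $1$. For $T\ge3$ and $L\ge1$, define
$$E(p)=\sup_\psi\Big|\int(F_p-W_L*F_p)(Ts)\,d\nu(s)\Big|,$$
where $\psi$ is supported in $\mathcal S$ and $\|\psi\|_{\rm Lip}\le1$. For $|t|\le3T/2$, (1) gives $F_{p\oplus v}(t)-F_p(t)=O(T|v|)$. Hence
$$E(p\oplus v)=E(p)+O(T|v|+L/T).\tag{10}$$

**Proposition 7.** *Let $0<\varepsilon<1/100$ and $B\ge1$. There is $\delta\in(0,\varepsilon]$ such that the following holds for all large $N=2^n$.*

*Let $\Omega$ be an ellipsoid that lies in the ball of radius $r_1$, contains the ball of radius $1/T$, and contains the ball of radius $r$ in some linear hyperplane. Assume*
$$LN^{1+2\varepsilon}\le Tr,\qquad Tr_1\le N^B,\qquad r_1\log T\le N^{-2\varepsilon}.\tag{11}$$
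*Assume also that $|\nu|(I)\le N^{\delta-1}$ for every interval $I$ of length $1/N$. Then, for $p\in\mathcal C$, the set*
$$\{v\in\tfrac12\Omega:E(p\oplus v)>N^{-\delta}\}$$
*can be covered by $N^{-m+18m\varepsilon}T^D|\Omega|$ balls of radius $1/T$.*

*Proof.* Let $\delta_0$ come from Proposition 6 with $B+2$ in place of $B$, and put $\delta=\delta_0/20$. Note that (11) implies $T/L\ge N$.

First fix one $\psi$ with $\|\psi\|_{\rm Lip}\le1$, supported in a fixed compact neighbourhood $\mathcal S'\subset\mathcal O$ of $\mathcal S$. For $q=(q_0,q_1,q_2)\in\Pi_p$ with $q_0\in J$, put
$$\kappa_q(u)=\psi\big(T(q-q_0)+u\big),\qquad\widetilde F_v(t)=\sum_q\kappa_q\big(t+T\phi_v(q_0)\big).$$
We keep only those $q$ with $\kappa_q\not\equiv0$.

Let $v\in2\Omega$. If a triple contributes to $\widetilde F_v$, or to $F_{p\oplus v}$ on $[-3T/2,3T/2]$, then its gaps or those of its image are $\asymp1/T$. By (1),
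$$T\big(\phi_v(q)-\phi_v(q_0)\big)=T(q-q_0)+O(r_1\log T).$$
It follows that every unit interval contains $O(1)$ of the points $T\phi_v(q_0)$, counted with multiplicity. In particular $\widetilde F_v$ has bounded Lipschitz norm. It also follows that
$$F_{p\oplus v}(t)=\widetilde F_v(t)+O(N^{-2\varepsilon})\qquad(|t|\le3T/2).$$
We may therefore replace $F_{p\oplus v}$ by $\widetilde F_v$ in the integral defining $E$, at a cost $O(N^{-2\varepsilon})$.

Put $P_\xi=W_{1/\xi}-W_{2/\xi}$, where $\xi=2^j/L\le N$ and $j\ge1$. There are $O(\log N)$ such $\xi$, and telescoping gives
$$\widetilde F_v-W_L*\widetilde F_v=\sum_\xi P_\xi*\widetilde F_v+O(1/N).$$
The Fourier transform of $P_\xi$ is supported in $\xi/2\le|\lambda|\le2\xi$. With $\xi'=\min(\xi,1)\ge1/L$, we have $|P_\xi*\kappa_q(u)|\ll\xi'(1+\xi'|u|)^{-4}$. Thus, for every $s$ and every $y\ge0$,
$$\sum_{q:\,|s+\phi_v(q_0)|\ge y}\big|P_\xi*\kappa_q\big(T(s+\phi_v(q_0))\big)\big|\ll(1+Ty/L)^{-3}.\tag{12}$$

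Fix $\xi$. Let $j=(s,q)$ range over pairs with $s\in\operatorname{supp}\nu$ and $|s+q_0|\le Cr_1$, where $C$ is a large constant. Put
$$s(j)=q_0,\qquad\Psi_j(v)=\nu(\{s\})\,P_\xi*\kappa_q\big(T(s+\phi_v(q_0))\big).$$
The omitted pairs have $|s+\phi_v(q_0)|\ge r_1$, so they contribute $O(N^{-3})$ by (12).

By Fourier inversion, the $\Psi_j$ have the form required in Proposition 6, with
$$\Lambda=T\xi\ge T/L,\qquad\sum_j\|c_j\|_1\ll\xi Tr_1\le N^{B+1}.$$
If $|I|=1/N$, then $|\phi_v(I)|\le2/N$ by (1). Using (12),
$$\sum_{s(j)\in I}|\Psi_j(v)|\ll\int\big(1+N\operatorname{dist}(-s,\phi_vI)\big)^{-3}d|\nu|(s)\ll N^{\delta-1}.$$
So (7) holds with $\delta_0$. Apply Proposition 6 for each $\xi$. The integral for our fixed $\psi$ is then $O(N^{-\delta_0}\log N)$ outside a subset of $\Omega$ of measure $O(N^{-m+17m\varepsilon}|\Omega|\log N)$.

To treat all $\psi$ together, interpolate on a grid of mesh $N^{-2\delta}$. Each admissible $\psi$ is uniformly within $O(N^{-2\delta})$ of a combination, with bounded coefficients, of $O(N^{6\delta})$ fixed tent functions. These are supported in $\mathcal S'$ and have Lipschitz norm $O(N^{2\delta})$. Hence
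$$E(p\oplus v)\ll N^{-2\delta}+N^{8\delta-\delta_0}\log N\ll N^{-2\delta}$$
outside a set $\Omega'\subset\Omega$ of measure $O(N^{7\delta-m+17m\varepsilon}|\Omega|)$.

Finally, let $v\in\frac12\Omega$ satisfy $E(p\oplus v)>N^{-\delta}$. By (10), applied at $p\oplus v$, the ball of radius $N^{-2\delta}/T$ about $v$ lies in $\Omega'$. A maximal $1/T$-separated set of such $v$ therefore has $O((TN^{2\delta})^D|\Omega'|)$ elements. Since $(2D+7)\delta<m\varepsilon$, the proposition follows. ∎

## 6. Proof of Theorem A

**The exceptional set.** Fix $\varepsilon$, a compact $\mathcal S\subset\mathcal O$, and $\mathcal C=\{|\tau|\le1\}\times G_0$ with $G_0\subset G$ compact. For $T$ a large power of two, put
$$M_0=T^{1/\alpha},\qquad L=TM_0^{\varepsilon-1}.$$
Let $N$ be the largest power of two not exceeding $M_0^{1-6\varepsilon}$. Let $\Omega$ be the ball of radius $r=r_1=N^{-3\varepsilon}$. Then (11) holds with $B=2\alpha$. Take $\delta$ from Proposition 7 and put $\delta_1=\delta/(20\alpha)$.

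Since $t_k\asymp k^\alpha$, there are $O(M_0)$ indices with $t_k\le T$. Divide them into $O(M_0^{\delta_1})$ consecutive blocks of length $\lceil M_0^{1-\delta_1}\rceil$. Outside the first block, the points $t_k/T$ are separated by $\gg M_0^{-1-\alpha\delta_1}$.

For each complete block other than the first, let $\nu$ put mass $b_k/M_0$ at $t_k/T$. For $|I|=1/N$ we have $|\nu|(I)\ll M_0^{\alpha\delta_1}/N$, so Proposition 7 applies.

Let $Z_T$ be the set of $p\in\mathcal C$ with $E(p)>N^{-\delta}$ for at least one of these blocks. Cover $\mathcal C$ by $O(r^{-D})$ sets $p\oplus\frac12\Omega$. Proposition 7 then covers $Z_T$ by
$$O\big(M_0^{\delta_1}T^DN^{-m+18m\varepsilon}\big)=O\big(T^{D-m/\alpha+25m\varepsilon}\big)$$
balls of radius $O(1/T)$. The same bound holds for its projection to the $\tau$-coordinate.

By the Hausdorff–Cantelli lemma, the set of $\tau$ lying in infinitely many of these projections has dimension at most $D-m/\alpha+25m\varepsilon$. Let $\mathcal E_\varepsilon$ be the union of these sets over countable exhaustions by $G_0$ and $\mathcal S$. It satisfies the same dimension bound.

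**The estimate outside $\mathcal E_\varepsilon$.** Fix $\tau\notin\mathcal E_\varepsilon$ and a compact $K\subset G/\Gamma_\tau$. Constants may now depend on both. Choose $\mathcal S$ large enough to represent the functions supported in $K$. Choose $G_0$ so that $a_u^{-1}K\subset G_0\Gamma_\tau/\Gamma_\tau$ for $1\le u\le2$.

Let $f=f_\psi$ be supported in $K$, with $\|f\|_{\rm Lip}\le1$. Let $M$ be large, and suppose $a_{t_M}^{-1}x\in K$. Take the power of two $T$ with $t_M\le T<2t_M$. Then $M\asymp M_0$ and $x=a_Tx_p$ for some $p\in\mathcal C\setminus Z_T$. Thus $f(h_tx)=F_p(t)$.

In the sum over $k\le M$, discard the first block and any incomplete last block. This costs $O(M_0^{1-\delta_1})$. On the remaining indices, replace $F_p$ by $W_L*F_p$. This costs $O(M_0^{1+\delta_1}N^{-\delta})$. Both errors save a power of $M$.

Put $Y_k=Y_p((-t_k+iL)/T)$. By (5) and the Lipschitz property of $\log Y_p$,
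$$\int_0^u\Big(F_p(t_k+u')-\int f\,d\mu\Big)du'\ll(L+|u|)(Y_k/L)^c\qquad(u\in\mathbb R).$$
Integration by parts against $W_L$, together with the trivial bound, gives
$$W_L*F_p(t_k)-\int f\,d\mu\ll\min\big(1,(Y_k/L)^c\big).$$

Choose $l$ with $2^{-l}\asymp L/T$. Each dyadic interval of this length contains $O(2^{-l}M_0^{1+\alpha\delta_1})$ of the remaining points $-t_k/T$. Lemma 3 therefore gives $\sum_kY_k^{1/4}\ll M_0^{1+\alpha\delta_1}$. Splitting according to whether $Y_k>L^{1/2}$, we obtain
$$\sum_k\min\big(1,(Y_k/L)^c\big)\ll M_0L^{-c/2}+M_0^{1+\alpha\delta_1}L^{-1/8}.$$
This saves a power of $M$, because $L\ge M_0^\varepsilon$ and $\alpha\delta_1\le\varepsilon/20$.

The set where the conclusion of Theorem A fails is thus contained in $\mathcal E_\varepsilon$ for every $\varepsilon$. Its dimension is at most $D-m/\alpha$, which is the stated bound. ∎

## 7. Proof of Theorem B

A non-dense orbit is biased at every large scale. We will use Proposition 7 with a fixed $N$ at successive scales and multiply the savings.

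Let $\mathcal X$ be the part of $\mathcal R/\Gamma$ lying over $\{|\tau|\le1\}$, with a fixed Riemannian metric. It is compact, and it is the image of some $\mathcal C=\{|\tau|\le1\}\times G_0$. The group $G$ acts on $\mathcal X$ and preserves $\tau$.

Fix a nonzero $\psi\ge0$ in $C_c(\mathcal O)$ with $\|\psi\|_{\rm Lip}\le1$, and let $\mathcal S$ be its support. Put
$$Z=\{z\in\mathcal X:f_\psi(h_{t_k}z)=0\text{ for all }k\}.$$
Countably many such sets contain all points with non-dense sampled orbit. It suffices to show that the projection of $Z$ to the $\tau$-coordinate has dimension at most $D-m=d/2+2$.

By unique ergodicity in each fibre [Fu], every $h_t$-invariant probability measure on $\mathcal X$ is an average of the Haar measures of the fibres. By compactness, the ergodic averages of $f_\psi$ converge to its fibre means uniformly on $\mathcal X$. These means are bounded below. So there is $\eta>0$ such that $W_L*F_p\ge\eta$ for all large $L$, uniformly in $p\in\mathcal C$ and $T$.

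Fix $\varepsilon$, and take $\delta$ from Proposition 7 with $B=3$. Let $R=2^b$ be large, and put $L=R^\varepsilon$. Let $N$ be the largest power of two not exceeding $R^{1-4\varepsilon}$. We may assume $N^{-\delta}<\eta$. Put
$$T_j=R^j,\qquad Z_j=a_{T_j}^{-1}Z.$$

Since $t_{k+1}/t_k\to1$, for large $j$ each dyadic interval of length $1/N$ in $[0,1)$ contains a point $t_k/T_j$. Choose one from each, and let $\nu_j$ be the uniform probability measure on them. Define $E_j$ using $\nu_j,T_j,L$. Then
$$x_p\in Z_j\quad\Longrightarrow\quad E_j(p)\ge\eta>N^{-\delta}.\tag{13}$$

**Claim.** *If $R$ is large, then for all large $j$ and every ball $U$ of radius $1/T_{j-1}$, the set $a_R^{-1}(U\cap Z_{j-1})$ can be covered by $R^{D-m+23m\varepsilon}$ balls of radius $1/T_j$.*

*Proof.* Write $T=T_j$. Implied constants are independent of $R$ unless indicated. For some $p\in\mathcal C$, the points of $U$ have the form $x_{p\oplus v}$ with $|v|\ll R/T$.

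Write $a_R^{-1}$ as $b$ applications of $a_2^{-1}$. After each application, return the base point to $\mathcal C$ by an element of $\Gamma$. These elements lie in a fixed finite set. Let $p'\in\mathcal C$ be the final base point. Then
$$a_R^{-1}x_{p\oplus v}=x_{p'\oplus v'},\qquad v'=\mathsf Av+O_R(|v|^2),$$
for a linear map $\mathsf A$ which we now compute.

In our coordinates, $a_2^{-1}$ acts by $(\dot\tau,Q)\mapsto(\dot\tau,\operatorname{Ad}(a_2^{-1})Q)$. Each return map has derivative $(\dot\tau,Q)\mapsto(\dot\tau,Q+\mathsf B\dot\tau)$, with $\|\mathsf B\|\ll1$. Therefore
$$\mathsf A(\dot\tau,Q)=\Big(\dot\tau,\ \operatorname{Ad}(a_R^{-1})Q+\sum_{i<b}\operatorname{Ad}(a_2^{-i})\mathsf B_i\dot\tau\Big),$$
$$\mathsf A^{-1}(\dot\tau,Q)=\Big(\dot\tau,\ \operatorname{Ad}(a_R)Q-\sum_{i<b}\operatorname{Ad}(a_2^{b-i})\mathsf B_i\dot\tau\Big).$$

The eigenvalues of $\operatorname{Ad}(a_2)$ are $2,1,\frac12$. Hence $\det\mathsf A=1$ and $\|\mathsf A^{\pm1}\|\ll R$. Moreover, all coordinates of $\mathsf A^{-1}v$ are $O(b|v|)$, except the one belonging to the eigenvalue $2$. On the hyperplane where that coordinate vanishes, $|\mathsf A^{-1}v|\ll b|v|$.

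Let $\Omega$ be the image under $\mathsf A$ of the ball of radius $CR/T$, with $C$ a large constant. Then:

* $|\Omega|\ll(R/T)^D$, and $\Omega$ lies in a ball of radius $r_1=O(R^2/T)$;
* $\Omega$ contains the ball of radius $1/T$;
* $\Omega$ contains the ball of radius $r=R/(bT)$ in a hyperplane;
* for large $j$, all the vectors $v'$ above lie in $\frac12\Omega$.

For large $R$ we have $LN^{1+2\varepsilon}\le R^{1-\varepsilon}\le Tr$ and $Tr_1\le N^3$. For large $j$ we have $r_1\log T\le N^{-2\varepsilon}$. Also $\nu_j(I)\le2/N$ whenever $|I|=1/N$. Thus Proposition 7 applies at $p'$.

By (13), our set is covered by
$$O(R^DN^{-m+18m\varepsilon})=O(R^{D-m+22m\varepsilon})$$
balls of radius $1/T$. This proves the claim. ∎

By induction, $Z_j$ is covered by $O\big(T_j^{D-m+23m\varepsilon}\big)$ balls of radius $1/T_j$, with a constant independent of $j$. Each $Z_j$ has the same projection to the $\tau$-coordinate as $Z$. That projection therefore has upper box dimension at most $D-m+23m\varepsilon$. Letting $\varepsilon\to0$ proves Theorem B. ∎
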